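# The three-dimensional Cahn–Hilliard–Cook equation: global well-posedness and an explicit scheme with optimal pathwise rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Cahn–Hilliard equation on the three-dimensional torus with its physical noise, the divergence of space-time white noise. We prove that the renormalised equation is globally well posed and comes down from infinity. We also prove that an explicit, fully discrete exponential Euler scheme converges almost surely with the optimal order 1/2 in the frequency cutoff. After truncation of its output, the scheme converges in every $L^p(\Omega)$. The main tool is a deterministic $L^\infty$ estimate that replaces the missing maximum principle.

## 1. Introduction

Let $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ with normalised measure. Put $A=-\Delta$ and $S(t)=e^{-tA^2}$, and let $W$ be a two-sided cylindrical Wiener process on $L^2(\mathbb T^3)$. Cook's model of phase separation [1], also called Model B, is
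$$du=-A(Au+u^3-\mathsf m u)\,dt+\sqrt{2A}\,dW,\qquad \mathsf m\in\mathbb R.\tag{1}$$
The fluctuation–dissipation relation dictates this noise. Solutions have spatial regularity just below $-1/2$, so the cube must be renormalised.

### Previous results

**Numerics.** Cai, Qi and Wang [2] proved strong convergence of an explicit scheme, with temporal order $\gamma/4$. They assume that the noise covariance $Q$ satisfies $\|A^{(\gamma-2)/2}Q^{1/2}\|_{HS}<\infty$ for some $\gamma\in(d/2,4]$. Cook's noise satisfies this bound only for $\gamma<1-d/2$.

For non-conservative white noise, Cui, Hong and Sun [3] obtained strong temporal order almost $3/4$ in $d=1$. Djurdjevac, Gerencsér and Kremp [4] recently obtained order almost $1-d/8$ in probability for $d\le3$. They point out that Cook's noise is the physical one, and do not treat it.

**Well-posedness.** In $d=2$, Röckner, Yang and Zhu [5] constructed global solutions of (1); see also Yamazaki [6]. In $d=3$, Hairer's theory gives local solutions [7]. To my knowledge, global existence was open in $d=3$, and no fully discrete scheme was known to converge.

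Global bounds [8, 9, 10] and lattice approximations [11] are known for the non-conservative $\Phi^4_3$ equation. Those bounds use $L^p$ energy estimates for large $p$ or the maximum principle. Both tools are unavailable for (1), as [5, 6] emphasise. There is also no local bound independent of boundary data, since every constant solves the noiseless equation.

### Results

A *cutoff* is a smooth even function $\chi:\mathbb R^3\to[0,1]$ equal to $1$ for $|k|\le\frac12$ and to $0$ for $|k|\ge1$. For $N\in\{1,2,4,\dots\}$, let $\Pi_N$ be the Fourier multiplier $\chi_k=\chi(k/N)$. Put $\tau=N^{-4}$ and $\Lambda=|k|^4+|l|^4+|k+l|^4$. With sums over nonzero $k$, $l$ and $k+l$, define
$$c_N=\sum_k\frac{\chi_k^2}{|k|^2},\qquad b_N=-\frac{\mathsf m}9+2\sum_{k,l}\frac{\chi_k^2\chi_l^2}{|k|^2|l|^2}\frac{|k+l|^2}{\Lambda},$$
$$\hat b_N=-\frac{\mathsf m}9+2\sum_{k,l}\frac{\chi_k^2\chi_l^2}{|k|^2|l|^2}\frac{\chi_{k+l}}{|k+l|^2}\frac{e^{\tau|k+l|^4}-1}{e^{\tau\Lambda}-1}.$$

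As usual for singular equations, the solution of (1) means the limit of the classical solutions of
$$du_N=-A\big(Au_N+u_N^3-(3c_N-9b_N)u_N\big)dt+\Pi_N\sqrt{2A}\,dW,\qquad u_N(0)=\Pi_Nu_0.\tag{2}$$
These are global and smooth in space [12].

Our scheme is a renormalised version of the accelerated exponential Euler method [13]. Set $U_N(0)=\Pi_Nu_0$ and, for $t\in\tau\mathbb N_0$,
$$\begin{aligned}U_N(t+\tau)={}&S(\tau)U_N(t)-A^{-1}(1-S(\tau))\Pi_N\big[U_N(t)^3-(3c_N-9\hat b_N)U_N(t)\big]\\&+\int_t^{t+\tau}S(t+\tau-r)\Pi_N\sqrt{2A}\,dW_r .\end{aligned}\tag{3}$$
Here $A^{-1}(1-S(\tau))$ vanishes on constants.

Write $Z_t=\int_{-\infty}^tS(t-r)\sqrt{2A}\,dW_r$, $\ \mathcal C^s=B^s_{\infty,\infty}$ and $\bar u_0=\int u_0$.

**Theorem 1.** Fix $T\in\mathbb N$ and $\kappa\in(0,\frac1{100})$. There are a constant $C$ and a random variable $\mathfrak Z\ge1$, with $\mathbb E\exp(\mathfrak Z^{1/13})<\infty$, such that almost surely the following holds for all $u_0\in\mathcal C^{-1/2-4\kappa}$. Put
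$$\mathfrak R=\mathfrak Z+\|u_0\|_{\mathcal C^{-1/2-4\kappa}},\qquad \Xi=\exp(C\mathfrak R^{41}).$$

**(a) Global well-posedness.** The functions $u_N-\Pi_NZ$ converge locally uniformly on $(0,T]\times\mathbb T^3$ to a function $v$ with
$$\|v(t)\|_\infty\le C\mathfrak R^{10}t^{-1/8-\kappa}.$$
The solution $u=Z+v$ tends to $u_0$ in distributions as $t\downarrow0$. The map $u_0\mapsto v(t)\in L^\infty$ is locally Lipschitz. Any two cutoffs give almost surely the same limit.

**(b) Coming down from infinity.** For every $\epsilon>0$ and $t\in(0,T]$,
$$\|u(t)-Z_t\|_\infty\le C_\epsilon\big(t^{-1/2-\epsilon}+\mathfrak Z^{10}+\bar u_0^{\,2}\big).$$
Thus the bound depends on $u_0$ only through its conserved mean.

**(c) Convergence of the explicit scheme.** For $N\ge\Xi$ and $t\in\tau\mathbb N\cap(0,T]$,
$$\|U_N(t)+(1-\Pi_N)Z_t-u(t)\|_\infty\le\Xi\,t^{-1/4}N^{-1/2+32\kappa}.$$

**Corollary 2.** Let $u_0\in\mathcal C^{-1/2}$ be deterministic.

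1. Almost surely, $\|U_N(T)-u(T)\|_{H^{-1}}=O(N^{-1/2+\epsilon})$ for every $\epsilon>0$.
2. Almost surely, every sequence $V_N$ with Fourier support in $\{|k|\le N\}$ satisfies $\liminf N^{1/2}\|V_N-u(T)\|_{H^{-1}}>0$. So the order $1/2$ is optimal.
3. Let $\hat U_N=U_N(T)$ if $\|U_N(T)\|_{H^{-1}}\le\log N$, and $\hat U_N=0$ otherwise. There is $c>0$ such that, for every $p<\infty$,
$$\|\hat U_N-u(T)\|_{L^p(\Omega;H^{-1})}\le C_p\,e^{-(\log N)^c}.$$

The polynomial rate is pathwise. I do not prove a polynomial rate in $L^p(\Omega)$.

The substitute for the maximum principle is the following estimate.

**Theorem 3.** Let $\delta>0$ and $G\ge1$. Suppose that $y$ is continuous on $[-G^{-2},0]\times\mathbb T^3$ and satisfies, in distributions,
$$\partial_ty=\Delta(-\Delta y+y^3+g),\qquad |g|\le G^3,\qquad \Big|\int y\Big|\le G.$$
Then $\|y(0)\|_\infty\le C_\delta G^{1+\delta}$.

It is essential that the exponent be close to $1$. A solution of (2) with $\|u_N-\Pi_NZ\|_\infty=M$ will produce a forcing of size $M^{8/3}$, and the resulting bound must be smaller than $M$.

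**Methods and credit.** We prove Theorem 3 by comparison with the porous medium equation at all scales above $1/G$. This borrows from the large-scale regularity method of Avellaneda–Lin, the comparison method of Caffarelli–Peral, and DiBenedetto's intrinsic scaling [14]. The separation of large and small scales follows [9, 10]. At small scales we subtract $Z$ as in [12], and use controlled paths and the sewing lemma [15] in the time variable. The stochastic estimates use power counting as in [7]. No result from the theory of regularity structures is needed.

## 2. Proof of Theorem 3

Mollify $y$ in space and backwards in time. This replaces $g$ by $g_\eta+(y^3)_\eta-y_\eta^3$, which is bounded by $2G^3$ for small $\eta$. After doubling $G$, we may therefore assume that $y$ and $g$ are smooth.

The rescaled function $y^{r,\lambda}(t,x)=\lambda^{-1}y(r^2\lambda^{-2}t,rx)$ solves an equation of the form
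$$\partial_ty=\Delta m,\qquad m=-\nu\Delta y+y^3+g,\tag{4}$$
with $\nu=(r\lambda)^{-2}$ and $|g|\le(G/\lambda)^3$. Call a smooth, spatially periodic solution of (4) on $[-4,0]\times\mathbb R^3$ *normalised* if $0<\nu\le1$, $|g|\le1$ and
$$\int_{-4}^0\int_{B_1(x_0)}y^4\le1\quad\text{for all }x_0\in\mathbb R^3 .$$

We first record a local energy estimate. Let $\rho=\exp(-\sqrt{1+|x-x_0|^2})$, so that $|\nabla^i\rho|\le C_i\rho$. Then
$$\frac12\frac d{dt}\int\rho y^2=\int m\,\Delta(\rho y),\qquad \int y^3\Delta(\rho y)=-3\int\rho y^2|\nabla y|^2+\frac34\int y^4\Delta\rho .$$
Using Young's inequality and $\int\rho|\nabla y|^2\le\epsilon\int\rho|\Delta y|^2+C_\epsilon\int\rho y^2$, we get
$$\frac d{dt}\int\rho y^2+\int\rho\big(\nu|\Delta y|^2+y^2|\nabla y|^2\big)\le C\int\rho\big(y^4+y^2+\nu^{-1}g^2\big).$$
For normalised $y$, integrate from a time in $(-4,-3)$ at which $\int\rho y^2\le C$. Uniformly in $x_0$,
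$$\sup_{[-3,0]}\int\rho y^2+\int_{-3}^0\!\int\rho\big(\nu|\Delta y|^2+y^2|\nabla y|^2\big)\le C\big(1+\nu^{-1}\|g\|_\infty^2\big).\tag{5}$$

**Lemma 4.** There is an absolute constant $C_0\ge2$ with the following property. For each $\vartheta\in(0,\frac12]$ there is $\epsilon>0$ such that, if $y$ is normalised and $\nu,\|g\|_\infty\le\epsilon$, then $y^{\vartheta,C_0}$ is normalised.

*Proof.* Let $\mathcal Q=(-3,0)\times B_1(x_0)$ and $\beta(s)=s^3+\nu s$. Then $m=\beta(y)+\tilde g$, where $\tilde g=g-\nu\Delta y-\nu y$. By (5),
$$\|\tilde g\|_{L^2(\mathcal Q)}^2\le C(\nu+\|g\|_\infty^2).$$

Let $\bar y$ solve $\partial_t\bar y=\Delta\beta(\bar y)$ in $\mathcal Q$, with $\bar y=y$ at $t=-3$ and $\beta(\bar y)=m$ on the lateral boundary. This nondegenerate problem has a bounded weak solution, smooth in the interior, with $m-\beta(\bar y)\in L^2H_0^1$ [16, Chapters 3 and 5].

The difference $e=y-\bar y$ solves $\partial_te=\Delta(m-\beta(\bar y))$ and vanishes initially. Testing with $(-\Delta_{\rm Dir})^{-1}e$ gives $\iint e\,(m-\beta(\bar y))\le0$. Since $e(\beta(y)-\beta(\bar y))\ge e^4/4$, we obtain
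$$\|e\|_{L^4(\mathcal Q)}^3\le4\|\tilde g\|_{L^{4/3}(\mathcal Q)}\le C\sqrt\epsilon .$$
In particular $\|\bar y\|_{L^4(\mathcal Q)}\le C$.

We bound $\bar y$ by Moser iteration. Let $p\ge4$, and let $\varphi$ with $0\le\varphi\le1$ vanish near the parabolic boundary. Testing with $\varphi^2|\bar y|^{p-4}\bar y$ gives, uniformly in $\nu\le1$,
$$\sup_t\int\varphi^2|\bar y|^{p-2}+\iint\big|\nabla(\varphi|\bar y|^{p/2})\big|^2\le Cp^C(1+\|\varphi\|_{C^1}^2)\iint_{\operatorname{supp}\varphi}(1+|\bar y|^p).$$
By Hölder's inequality and $H^1\subset L^6$, the power $5/3$ of the left side controls $\iint\varphi^{10/3}|\bar y|^{p+\frac23(p-2)}$.

Take $p_k=2+2(5/3)^k$, and cylinders $\mathcal Q_k$ shrinking geometrically from $\mathcal Q$ to $(-1,0)\times B_{1/2}(x_0)$. The integrals $I_k=1+\iint_{\mathcal Q_k}|\bar y|^{p_k}$ satisfy $I_{k+1}\le C^{k+1}I_k^{5/3}$. Hence $|\bar y|\le C$ on the limiting cylinder, with $C$ absolute. Consequently
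$$\int_{-4}^0\int_{B_1(x_0/\vartheta)}(y^{\vartheta,C_0})^4\le CC_0^{-4}+8\vartheta^{-5}\|e\|_{L^4(\mathcal Q)}^4 .$$
Choose $C_0$ so that the first term is at most $\frac12$. Then choose $\epsilon\le\vartheta^2$ so that the second term is also at most $\frac12$. ∎

**Lemma 5.** If $y$ is normalised and $\nu\ge\nu_0>0$, then $\|y(0)\|_\infty\le C(\nu_0)$.

*Proof.* Constants may depend on $\nu_0$. Let $w$ solve $\partial_tw=\Delta(-\nu\Delta w+g)$ with $w(-4)=0$. On $L^\infty$, the operators $\Delta e^{-\nu t\Delta^2}$ and $\nabla\Delta e^{-\nu t\Delta^2}$ have norms $O(t^{-1/2})$ and $O(t^{-3/4})$. Hence $|w|+|\nabla w|\le C$. The computation leading to (5) also gives $\iint\rho|\Delta w|^2\le C$.

Put $\psi=y-w$, $\ n=-\nu\Delta\psi+y^3$ and $k=y^3-\psi^3$. Then $\partial_t\psi=\Delta n$. The energy $\mathcal E=\int\rho(\frac\nu2|\nabla\psi|^2+\frac14\psi^4)$ satisfies
$$\begin{aligned}\mathcal E'&=\int\big[\rho(n-k)-\nu\nabla\rho\cdot\nabla\psi\big]\Delta n\\&\le-\frac12\int\rho|\nabla n|^2+C\int\rho\big(n^2+k^2+|\nabla k|^2+|\nabla\psi|^2+|\nabla^2\psi|^2\big).\end{aligned}$$
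We have
$$|k|+|\nabla k|\le C\big(1+y^2+(1+|y|)|\nabla y|\big),\qquad \int\rho|\nabla^2\psi|^2\le C\int\rho(|\Delta\psi|^2+|\nabla\psi|^2).$$
So by (5), every positive term except the one containing $n^2$ has bounded integral over $(-3,0)$.

For that term, on each unit cube,
$$\|n\|_2^2\le\epsilon\|\nabla n\|_2^2+C_\epsilon\|n\|_1^2,\qquad \|n\|_1^2\le C\big(\|\Delta\psi\|_2^2+\|y\|_2^2\|y\|_4^4\big).$$
By (5), $\|y\|_2\le C$ on every unit cube. Sum over the cubes with weight $\rho$ and absorb the gradient. This gives $\int_{-3}^0(\mathcal E')_+\le C$.

Since also $\int_{-3}^0\mathcal E\le C$, the energy is bounded on $[-3,0]$, uniformly in $x_0$. Thus $y(t)$ is bounded in $L^6$ on unit cubes, and $y^3+g$ is bounded in $L^2$ on unit cubes. The operator $\Delta e^{-\nu t\Delta^2}$ maps uniformly local $L^2$ to $L^\infty$ with norm $O(t^{-7/8})$. Duhamel's formula from time $-1$ finishes the proof. ∎

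*Proof of Theorem 3.* Let $D=\|A^{-1/2}(y-\int y)\|_2^2$, so that $D\le\|y\|_4^2$. Testing the equation with $A^{-1}(y-\int y)$ gives
$$D'+\|y\|_4^4\le CG^4 .$$
In particular $D'+D^2\le CG^4$, so $D\le CG^2$ on $[-G^{-2}/2,0]$. For $\lambda\ge3G$ it follows that
$$\lambda^{-2}\int_{-4\lambda^{-2}}^0\|y\|_4^4\le C\big((G/\lambda)^2+(G/\lambda)^4\big).$$

Take $\vartheta=C_0^{-1-1/\delta}$ and the corresponding $\epsilon$ from Lemma 4. Let $\lambda_0=C_\delta'G$ with $C_\delta'$ large. Then $y^{1,\lambda_0}$ is normalised, and its $\nu$ and forcing are at most $\epsilon$.

The function $y^{\vartheta^n,C_0^n\lambda_0}$ has parameter $\nu_n=\lambda_0^{-2}C_0^{2n/\delta}$ and forcing at most $\epsilon$. By Lemma 4 it is normalised up to and including the first $n$ with $\nu_n>\epsilon$. For this $n$, Lemma 5 gives $\|y(0)\|_\infty\le C_\delta C_0^n\lambda_0$. Finally, $\nu_n\le1$ means $C_0^n\le\lambda_0^\delta$. ∎

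## 3. A common framework for the equation and the scheme

From now on, constants depend only on $T$, $\kappa$, $\mathsf m$ and two fixed cutoffs. Set
$$\omega=\tfrac18-\kappa,\quad\mu=\tfrac18+\kappa,\quad\alpha=\tfrac18-3\kappa,\quad\theta=\tfrac18-8\kappa,\quad a=\tfrac12+\alpha .$$
Then $\mu+\omega=\frac14$, $\ \alpha+\mu=2\omega$ and $a=\frac14+3\omega$.

We treat the two kinds of *approximation* together, with the following conventions.

| | $\tau$ | time set $\mathbb D$ | $\underline r$ | $P$ | $b$ | $v$ |
|---|---|---|---|---|---|---|
| equation (2) | $0$ | $\mathbb R$ | $r$ | Id | $b_N$ | $u_N-\Pi_NZ$ |
| scheme (3) | $N^{-4}$ | $\tau\mathbb Z$ | $\tau\lfloor r/\tau\rfloor$ | $\Pi_N$ | $\hat b_N$ | $U_N-\Pi_NZ$ |

Let $z_r=\Pi_NZ_{\underline r}$. For $r\ge0$ put $X=z^2-c_N$ and $H=z^3-3c_Nz$, and extend $X$ and $H$ by zero to $r<0$. Define
$$\mathcal Jf(t)=\int_{-\infty}^tPAS(t-r)f_r\,dr,\qquad Y=\mathcal JH,\qquad\Theta=\mathcal JX .$$
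For $0\le t_0\le t$ in $\mathbb D$, both approximations satisfy
$$v_t=S(t-t_0)v_{t_0}-\mathcal J(F1_{[t_0,\infty)})(t),\tag{6}$$
where
$$F_r=H_r+3v_{\underline r}X_r+3v_{\underline r}^2z_r+v_{\underline r}^3+9b(v_{\underline r}+z_r).$$

Write $f_{st}=\int_s^tf_r\,dr$ and $\delta v_{st}=v_t-v_s$. For $s\le t$ in $\mathbb D$ define, pointwise in space,
$$\mathbb A_{st}=\int_s^t\delta Y_{s\underline r}\,z_r\,dr,\qquad \mathbb B_{st}=\int_s^t(\delta Y_{s\underline r}X_r-3bz_r)\,dr,\qquad \mathbb C_{st}=\int_s^t(\delta\Theta_{s\underline r}X_r-b)\,dr .$$

### Pairs

To obtain bounds and error estimates in one argument, we work with *pairs* of approximations.

- The component $\flat$ is of either kind and has parameter $N$.
- The component $\sharp$ solves (2) with parameter $N$ or $2N$.

Their cutoffs and initial data may differ. For a pair, $\tau$ and $\mathbb D$ refer to $\flat$. A pair is *diagonal* if its components coincide.

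All operations act componentwise, and $\mathsf Dw=w^\flat-w^\sharp$. Given $\varepsilon\ge N^{-4\theta}$ and a time scale $\lambda>0$, set
$$|w|_\lambda=\max(|w^\flat|,|w^\sharp|)+\varepsilon^{-1}\lambda^\theta|\mathsf Dw| .$$
Bounds are uniform in the spatial point unless it is displayed. We use three properties.

- **(P1)** The norm $|\cdot|_\lambda$ is submultiplicative.
- **(P2)** If $\lambda'\le\lambda$, then $|w|_{\lambda'}\le|w|_\lambda\le(\lambda/\lambda')^\theta|w|_{\lambda'}$. So for $e\ge\theta$, the bound $|w|_{\lambda'}\le\lambda'^e$ implies $|w|_\lambda\le\lambda^e$.
- **(P3)** If $\lambda\le N^{-4}$, then $|w|_\lambda\le3\max(|w^\flat|,|w^\sharp|)$.

### A Schauder estimate

Let $n\ge1$ and $\sigma=(r+\tau)^{1/4}$. After rescaling frequencies by $\sigma$, the symbol of $\sigma^{2n}PA^nS(r)$ stays in a bounded subset of Schwartz space. Use Poisson summation for $r\le1$ and exponential decay for $r\ge1$. The kernel $k_n$ of $PA^nS(r)$ then satisfies
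$$|\nabla^ik_n(r,x)|\le C_{i,n,m}\,\sigma^{-3-2n-i}(1+|x|/\sigma)^{-m}\quad\text{for all }m.\tag{7}$$
For $r\ge\tau$, the kernel of $(1-P)A^nS(r)$ satisfies (7) with an extra factor $\tau/r$. This is because its symbol vanishes for $|k|\le N/2$.

**Lemma 6.** Let $\frac12+\theta<a'<\frac34$ and $0\le\beta\le\frac14$. Fix $s<t$ and $x$. Let $f$ be a pair of bounded functions that vanish for sufficiently negative times. Suppose that for all real $s'<t'\le t$ and all $x'$,
$$|f_{s't'}(x')|_{t'-s'}\le(t'-s')^{a'}d^\beta,\qquad d=|s'-s|+|t'-s|+|x'-x|^4+\tau .$$

1. If $\lambda=t-s\ge\tau$, then $|\mathcal Jf(t,x)-\mathcal Jf(s,x)|_\lambda\lesssim\lambda^{a'+\beta-1/2}$.
2. If $\beta=0$, then for all $t_1,t_2\le t$ and $\lambda=|t_1-t_2|+|x_1-x_2|^4$,
$$|\mathcal Jf(t_1,x_1)-\mathcal Jf(t_2,x_2)|_\lambda\lesssim\lambda^{a'-1/2}.$$

*Proof.* First consider a single function, with any exponent $a'\in(\frac12,\frac34)$. Integration by parts gives
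$$\mathcal Jf(t')=\int_0^\infty PA^3S(r)f_{t'-r,t'}\,dr.\tag{8}$$
Split $f$ at time $s-\lambda$. By (7), the recent part contributes at $(s,x)$ and at $(t,x)$ at most
$$C\int_0^\infty r^{-3/2}\min(r,\lambda)^{a'}(\lambda+r)^\beta dr\lesssim\lambda^{a'+\beta-1/2}.$$
The contribution of the old part has time derivative at most $C\int_\lambda^\infty r^{-5/2+a'+\beta}dr$ on $[s,t]$. This proves 1.

When $\beta=0$, the restriction $\lambda\ge\tau$ was not used. Spatial increments are then bounded by
$$C\int_0^\infty r^{-3/2+a'}\min(1,|x_1-x_2|r^{-1/4})\,dr\lesssim|x_1-x_2|^{4a'-2}.$$
This proves 2.

For a pair, apply these bounds to each component. By (P3), it remains to treat the difference when $\lambda\ge\tau$. We have
$$\mathsf D\mathcal Jf=\mathcal J^\flat\mathsf Df-(1-P^\flat)\mathcal J^\sharp f^\sharp .$$
The scalar estimate with exponent $a'-\theta$ handles the first term. The second term vanishes if $\tau=0$. Otherwise, by (8), it is bounded at each of the two points by
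$$C\int_0^\infty r^{-3/2+a'}\min(1,\tau/r)(\lambda+r)^\beta dr\lesssim\tau^{a'-1/2}\lambda^\beta\le\varepsilon\lambda^{a'+\beta-1/2-\theta}.\qquad∎$$

## 4. Bounds on the noise

Assign a degree and an exponent to each object as follows.

| $\mathbb O$ | $z$ | $X$ | $H$ | $\mathbb A$ | $\mathbb C$ | $\mathbb B$ |
|---|---|---|---|---|---|---|
| $\deg$ | 1 | 2 | 3 | 4 | 4 | 5 |
| $e$ | 7/8 | 3/4 | 5/8 | 1 | 1 | 7/8 |

**Proposition 7.** There is $\mathfrak Z\ge1+\sup_{0\le t\le T}\|Z_t\|_{\mathcal C^{-1/2-4\kappa}}$, with $\mathbb E\exp(\mathfrak Z^{1/13})<\infty$, such that the following holds. For all pairs, all $s<t$ in $\mathbb D\cap[0,T+1]$ and $\lambda=t-s$,
$$|\mathbb O_{st}|_\lambda\le\mathfrak Z\lambda^{e-\kappa\deg},\qquad|\delta\Theta_{st}|_\lambda\le\mathfrak Z\lambda^{2\omega}.\tag{9}$$
For $z$, $X$ and $H$, the bound also holds for $s,t\notin\mathbb D$.

*Proof.* Put $h=1/N$ and $L=\lambda^{1/4}$. Write $\lessapprox$ for an inequality up to a constant times a power of $\log(2N)$. Steps 1–4 prove that
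$$\mathbb E|\mathsf D\mathbb O_{st}(x)|^2\lessapprox hL^{8e-1}\qquad\text{when }L\ge h.\tag{10}$$

**Step 1: kernels.** For $w=(r,x)$ put $\langle w\rangle=h+|r|^{1/4}+|x|$, and write $\langle r\rangle=\langle(r,0)\rangle$. Let $C(p,q)=\mathbb E\,z(p)z(q)$ and
$$K\big((r,x),(r',x')\big)=1_{r'<\underline r}\,k_1(\underline r-r',x-x').$$
For (2) we may replace $P=\mathrm{Id}$ by $\Pi_{16N}$ here, since all functions involved have frequencies at most $6N$. Then
$$|C|\lesssim\langle p-q\rangle^{-1},\quad|\mathsf DC|\lesssim h\langle p-q\rangle^{-2},\quad|K|\lesssim\langle p-q\rangle^{-5},\quad|\mathsf DK|\lesssim h\langle p-q\rangle^{-6}.\tag{11}$$
The cross-covariance of $z^\flat$ and $z^\sharp$ also differs from $C^\sharp$ by $O(h\langle p-q\rangle^{-2})$. With $\rho=\min(\langle p-q\rangle,\langle p'-q\rangle)$, we further have
$$|C(p,q)-C(p',q)|\lesssim\langle p-p'\rangle\rho^{-2},\qquad|K(p,q)-K(p',q)|\lesssim\langle p-p'\rangle^4\rho^{-9},\tag{12}$$
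where the second bound is for $p,p'$ with the same spatial coordinate.

The bounds on $K$ follow from (7), from $\partial_rk_1=-k_3$, and from the fact that all cutoffs agree on $|k|\le N/2$. If the two times lie on opposite sides of the jump of the indicator, use (7) with $m=9$.

For $C$, decompose into dyadic frequency blocks $2^j\lesssim N$. Block $j$ is $O(2^j(1+2^j\langle p-q\rangle)^{-m})$ for every $m$. Moving $p$ to $p'$ gains a factor $2^j\langle p-p'\rangle$. Changing the approximation gains a factor $2^jh$. Summing over $j$ gives the claims.

We will use two elementary integral bounds. First,
$$\int_s^t\!\!\int_s^t\langle r-r'\rangle^{-m}\,dr\,dr'\lessapprox L^{8-m}\qquad(0\le m\le4).\tag{13}$$
Second, on $[0,T+1]\times\mathbb T^3$, for $0\le k,m\le7$ with $2k+m\ge14$,
$$\iint\langle p-q\rangle^{-k}\langle q-q'\rangle^{-m}\langle q'-p'\rangle^{-k}\,dq\,dq'\lessapprox\langle p-p'\rangle^{14-2k-m}.\tag{14}$$
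This is the usual convolution estimate in homogeneous dimension $7$, applied twice.

**Step 2: Wick powers.** By (11), the covariance of ${:}z^m{:}$ is $O(\langle p-q\rangle^{-m})$. The covariance of $\mathsf D{:}z^m{:}$ is $O(h\langle p-q\rangle^{-m-1})$. Together with (13), this proves (10) for $z$, $X$ and $H$.

**Step 3: products.** The objects $\mathbb A,\mathbb B,\mathbb C$ correspond to $(i,j)=(1,3),(2,3),(2,2)$. In each case $8e-1=11-i-j$.

Put $p_r=(r,x)$. By Wick's formula, each object is its counterterm plus $\sum_nn!\binom in\binom jnT_n$, where
$$T_n=\int_s^t\!dr\int\!dq\;\mathcal K_r(q)\,{:}z(q)^{j-n}z(p_r)^{i-n}{:}\,,\qquad \mathcal K_r(q)=\big(K(p_r,q)-K(p_s,q)\big)C(p_r,q)^n .$$
The integral in $q$ is over positive times.

Telescope $\mathsf DT_n$ so that the difference falls on one of $\mathcal K_r$, $\ z(q)^{j-n}$ or $z(p_r)^{i-n}$. In the first case, take both Gaussian factors from $\sharp$. Record the position of the difference by $\beta_1,\beta_2,\beta_3\in\{0,1\}$, with sum $1$. Set
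$$m=j-n+\beta_2,\qquad m'=i-n+\beta_3,\qquad\zeta=j+n-3-\beta_3 .$$
Then
$$-2\le\zeta\le n,\qquad m'\le3,\qquad\zeta+m'=i+j-3\le2,\qquad 2(5+n+\tfrac{\beta_1}2)+m=14+\zeta.$$

Let $\mathcal K_r'$ denote $\mathcal K_r$ or $\mathsf D\mathcal K_r$, as appropriate. Symmetrisation is a contraction on each Wiener chaos. So the second moment of the term is at most
$$Ch^{\beta_2+\beta_3}\iint dr\,dr'\,\langle r-r'\rangle^{-m'}\iint dq\,dq'\,|\mathcal K'_r(q)|\,\langle q-q'\rangle^{-m}\,|\mathcal K'_{r'}(q')|.\tag{15}$$
We want the bound $hL^{8-\zeta-m'}=hL^{11-i-j}$.

*Case $\zeta\le0$.* Let $\rho=\min(\langle p_r-q\rangle,\langle p_s-q\rangle)$. Taking geometric means in (11) and (12) gives
$$|\mathcal K_r'|\lesssim h^{\beta_1/2}L^\sigma\rho^{-5-n-\beta_1/2-\sigma}\qquad(0\le\sigma\le1).$$
Choose $\sigma=-\zeta/2$, so that the power of $\rho$ is $-7+m/2$. Then (14) and (13) give the desired bound.

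*Case $\zeta>0$.* Treat the parts containing $K(p_s,q)$ and $K(p_r,q)$ separately.

On the support of $K(p_s,\cdot)$ we have $\langle p_r-q\rangle\ge\max(\langle p_s-q\rangle,\langle r-s\rangle)$. The first part is therefore bounded by
$$Ch^{\beta_1/2}\langle r-s\rangle^{-\zeta/2}\langle p_s-q\rangle^{-7+m/2}.$$
By (14), its contribution to (15) is
$$\lessapprox h\iint\langle r-s\rangle^{-\zeta/2}\langle r'-s\rangle^{-\zeta/2}\langle r-r'\rangle^{-m'}dr\,dr'\lesssim hL^{8-\zeta-m'}.$$

The second part is bounded by $Ch^{\beta_1/2}\langle p_r-q\rangle^{-5-n-\beta_1/2}$. Unless $n=2$ and $\beta_1=1$, estimate (14) applies and produces $\langle r-r'\rangle^{-\zeta}$. Then (13) gives the desired bound.

**Step 4: the exceptional terms and the counterterms.** Let $Q_r(q)=2K(p_r,q)C(p_r,q)^2$. Expanding in Fourier series, and summing a geometric series in the case of (3), gives
$$b=-\frac{\mathsf m}9+\int_{\mathbb R\times\mathbb T^3}Q_r(q)\,dq .$$
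Hence $|b|\lesssim\log(2N)$. By Step 2, the term $3b^\flat\mathsf Dz_{st}$ in $\mathsf D\mathbb B$ satisfies (10).

By (11), $|\mathsf DQ_r(q)|\lesssim h\langle p_r-q\rangle^{-8}$. Let $\eta_r$ be the integral of $\mathsf DQ_r$ over negative times. Then $|\eta_r|\lesssim h\langle r-s\rangle^{-1}$, so $\int_s^t|\eta_r|\,dr\lesssim hL^3$.

What remains of $\mathsf D\mathbb C$ is $-\int_s^t\eta_r\,dr$. This is $O(h^{1/2}L^{7/2})$, as required.

What remains of $\mathsf D\mathbb B$ is
$$3\int_s^t\!dr\int\!dq\;\mathsf DQ_r(q)\big(z^\sharp(q)-z^\sharp(p_r)\big)-3\int_s^t\eta_rz^\sharp(p_r)\,dr .$$
The last term has $L^2(\Omega)$ norm $O(hL^3h^{-1/2})$. For the first term, (12) shows that for any shift $w$ and any deterministic $|\psi|\le1$,
$$\mathbb E\Big|\int_s^t\psi(r)\big(z^\sharp(p_r-w)-z^\sharp(p_r)\big)dr\Big|^2\lesssim\langle w\rangle L^6 .$$
Here we used $\sup_q\int_s^t\langle p_r-q\rangle^{-2}dr\lesssim L^2$. By Minkowski's inequality, the first term has norm at most
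$$CL^3\int h\langle w\rangle^{-15/2}dw\lesssim h^{1/2}L^3.$$
This completes the proof of (10).

**Step 5: pathwise bounds.** Define
$$\mathfrak Y=1+\sup h^{1/2+\kappa}\|\Pi_NZ\|_{L^\infty([0,T+1]\times\mathbb T^3)}+\sup\frac{|\mathsf D\mathbb O_{st}(x)|}{h^{1/2-\kappa}\lambda^{e-1/8}} .$$
The suprema run over all $N$, cutoffs, pairs, objects, points $x$, and $s,t\in\mathbb D\cap[0,T+1]$ with $\lambda\ge h^4$.

The first supremum has Gaussian tails. Indeed, $\Pi_NZ$ has variance $O(N)$, and its increments satisfy Hölder bounds that are polynomial in $N$.

Each $\mathbb O$ is Lipschitz in its continuous variables, with constant $CN^C(1+\|z\|_\infty)^5$. So at level $N$ it suffices to control a net of $CN^{C'}$ points. By (10) and Gaussian hypercontractivity, the maximum of the quotient over this net has $L^p(\Omega)$ norm $\lessapprox p^{5/2}N^{C'/p-\kappa}$. This is summable over dyadic $N$ for large $p$. Hence $\|\mathfrak Y\|_{L^p}\le Cp^{5/2}$.

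By the definition of $\mathfrak Y$, for $\lambda\ge h^4$,
$$|\mathsf D\mathbb O_{st}|\lesssim\mathfrak Y\,(h^4/\lambda)^\theta\lambda^{e-\kappa\deg}.\tag{16}$$

It remains to bound single approximations by $C\mathfrak Y^5\lambda^{e-\kappa\deg}$. It suffices to do this for $\lambda\le CN^{-4}$, for the following reasons.

- For (2) and larger $\lambda$, start from the smallest dyadic $N_0$ with $N_0^{-4}\le\lambda$, and sum (16) from level $N_0$ to level $N$.
- For (3), compare with (2) using (16).
- For times off the grid, add at most two pieces shorter than $\tau$.

So let $\lambda\le CN^{-4}$. The bounds for $z,X,H$ follow from $|z|\le\mathfrak YN^{1/2+\kappa}$ and $c_N\lesssim N$. With (16) and (P3), this proves (9) for these three objects at all scales. Lemma 6 then gives
$$|\delta Y_{st}|_\lambda\lesssim\mathfrak Y^3\lambda^\alpha,\qquad|\delta\Theta_{st}|_\lambda\lesssim\mathfrak Y^2\lambda^{2\omega}.$$
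Insert these bounds, the pointwise bounds on $z$ and $X$, and $|b|\lesssim\log(2N)$ into the definitions of $\mathbb A,\mathbb B,\mathbb C$. This gives their bounds for $\lambda\le CN^{-4}$.

Finally take $\mathfrak Z=C\mathfrak Y^5$. Then $\|\mathfrak Z\|_{L^p}\le Cp^{25/2}$, which gives the stated integrability. ∎

## 5. The local estimate

We use the sewing lemma [15] in the following form. Let $\gamma'>1$, and suppose that
$$|\Phi_{st}-\Phi_{su}-\Phi_{ut}|\le(t-s)^{\gamma'}$$
for all $s<u<t$ in an interval of $\mathbb D$. If $\tau=0$, assume that $\Phi_{st}=o(t-s)$ uniformly. If $\tau>0$, assume that $|\Phi_{s,s+\tau}|\le\tau^{\gamma'}$. Then $|\Phi_{st}|\le C_{\gamma'}(t-s)^{\gamma'}$.

**Proposition 8.** There is $\eta_0\in(0,1)$ with the following property. Take a pair, $\varepsilon\ge N^{-4\theta}$ and $t_0\in\mathbb D\cap[0,T]$. Suppose that $R\ge\mathfrak Z$, $\ \tau\le\ell\le1$, $\ R\ell^\omega\le\eta_0$ and
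$$|S(t)v_{t_0}|_t\le Rt^{-\mu}\qquad(0<t\le\ell).$$
If $\tau>0$, suppose also that $\|v_{t_0}^\flat\|_\infty\le R\tau^{-\mu}$. Then, for $t\in\mathbb D\cap(0,\ell]$,
$$|v_{t_0+t}|_t\lesssim Rt^{-\mu},\qquad|v_{t_0+t}-S(t)v_{t_0}|_t\lesssim R^3t^\alpha.\tag{17}$$
For a diagonal pair, $f=F-v^3$ moreover satisfies
$$\|f_{st}\|_\infty\lesssim\mathfrak ZR^2(t-s)^a\qquad(t_0\le s<t\le t_0+\ell).\tag{18}$$

*Proof.* Shift time so that $t_0=0$, and set $F=0$ at negative times. The functions $H$ and $X$ keep their past values. We prove the result first for $\tau=0$. When $\tau>0$, we may then use all the estimates below for the diagonal pair $(v^\sharp,v^\sharp)$.

Define the remainder
$$E_{st}=\delta v_{st}+\delta Y_{st}+3v_s\,\delta\Theta_{st}.$$
For $t_*\in\mathbb D\cap[0,\ell]$, let $Q(t_*)$ be the least constant $Q$ such that the following hold whenever $0<s\le t\le\min(4s,t_*)$ in $\mathbb D$:

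- **(i)** $|v_s|_s\le QRs^{-\mu}$;
- **(ii)** $|v_t(x)-v_s(x')|_\lambda\le QRs^{-\mu}(\lambda/s)^\alpha$, where $\lambda=t-s+|x-x'|^4$;
- **(iii)** $|E_{st}|_\lambda\le QRs^{-\mu}(\lambda/s)^{\alpha+2\omega}$, where $\lambda=t-s$.

We will show that, for $Q\ge1$ and constants $C_1,C_2\ge1$,
$$Q(t_*-\tau)\le Q\quad\Longrightarrow\quad Q(t_*)\le C_1+C_2Q^3\eta_0^2.\tag{19}$$
Take $Q=2C_1$ and $\eta_0$ small. For $\tau>0$, induction gives $Q(t_*)\le2C_1$ for all $t_*$.

For $\tau=0$, the functions $v,Y,\Theta$ are $C^1$ on $[0,\ell]\times\mathbb T^3$. Hence $Q(t_*)$ is finite and continuous, and it tends to $0$ as $t_*\downarrow0$. A continuity argument gives the same conclusion.

**Step 1: local expansion of $F_{st}$.** Put
$$\Gamma_{st}=H_{st}+3v_sX_{st}+3v_s^2z_{st}+v_s^3(t-s)-6v_s\mathbb A_{st}-3\mathbb B_{st}-9v_s\mathbb C_{st}.$$
For (2), $F_{st}-\Gamma_{st}=o(t-s)$ uniformly. For (3), $F_{s,s+\tau}=\Gamma_{s,s+\tau}$ exactly.

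We have $\mathbb A_{st}-\mathbb A_{su}-\mathbb A_{ut}=\delta Y_{su}z_{ut}$. The corresponding expressions for $\mathbb B$ and $\mathbb C$ equal $\delta Y_{su}X_{ut}$ and $\delta\Theta_{su}X_{ut}$. Therefore
$$\begin{aligned}\Gamma_{st}-\Gamma_{su}-\Gamma_{ut}={}&-3E_{su}X_{ut}-3\big[2v_s(E_{su}-3v_s\delta\Theta_{su})+(\delta v_{su})^2\big]z_{ut}\\&+\delta v_{su}(6\mathbb A_{ut}+9\mathbb C_{ut})-\delta(v^3)_{su}(t-u).\end{aligned}\tag{20}$$
For $s<u<t\le t_*$, this involves $v$ only at times up to $t_*-\tau$.

Let $0<s<t\le\min(4s,t_*)$ in $\mathbb D$. Put $\lambda=t-s$, $\ \xi=\lambda/s\le3$ and $\eta=Rs^\omega\le1$. Use (i)–(iii), (9), (P2) and $\mathfrak Z\le R^{\deg}$. Up to constants, we obtain these bounds in $|\cdot|_\lambda$:

| quantity | bound | quantity | bound |
|---|---|---|---|
| $v$ | $Q\eta s^{-1/4}$ | $z_{ut}$ | $\eta s^{3/4}\xi^{7/8-\kappa}$ |
| $\delta v$ | $Q\eta s^{-1/4}\xi^{1/8-3\kappa}$ | $X_{ut}$ | $\eta^2s^{1/2}\xi^{3/4-2\kappa}$ |
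| $E$ | $Q\eta s^{-1/4}\xi^{3/8-5\kappa}$ | $\mathbb A,\mathbb C$ | $\eta^4s^{1/2}\xi^{1-4\kappa}$ |
| $\delta\Theta$ | $\eta^2\xi^{1/4-2\kappa}$ | $\mathbb B$ | $\eta^5s^{1/4}\xi^{7/8-5\kappa}$ |

By (P1), every term in (20) is
$$\lesssim Q^3\eta^3s^{1/4}\xi^\gamma=Q^3R^3s^a\xi^\gamma,\qquad\gamma=\tfrac98-7\kappa .$$
Since $\gamma-\theta>1$, the sewing lemma applies to both components of $F_{st}-\Gamma_{st}$ and to their difference. If $\tau>0$, the required one-step bound follows from the diagonal case and (P3). Thus $|F_{st}-\Gamma_{st}|_\lambda\lesssim Q^3R^3s^a\xi^\gamma$.

The last five terms of $\Gamma$ each carry at least the power $\xi^{7/8-5\kappa}=\xi^{a+2\omega}$. Hence
$$|F_{st}-H_{st}-3v_sX_{st}|_\lambda\lesssim Q^3R^3\lambda^a(\lambda/s)^{2\omega}.\tag{21}$$

**Step 2: an unweighted bound.** We claim that for all real $s<t\le t_*$, with $\lambda=t-s$,
$$|F_{st}|_\lambda\lesssim Q^3R^3\lambda^a.\tag{22}$$
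For the intervals of Step 1, this follows from (21) and the bounds
$$|H_{st}|_\lambda\le R^3\lambda^a,\qquad |v_sX_{st}|_\lambda\lesssim QR^3\lambda^a(\lambda/s)^\mu.$$

Suppose $\tau>0$. On the first cell, $F^\flat_{0\tau}=\Gamma^\flat_{0\tau}$ is bounded by the table with $s$ replaced by $\tau$. Inside any cell, $F^\flat$ is constant in time and $F^\sharp$ is covered by the diagonal case. So (P3) gives (22) on subintervals of cells.

A general interval is cut at the powers of $2$ and at the grid points nearest to its ends. The resulting bounds sum geometrically, by (P2) and $a>\theta$.

**Step 3: (i) and (ii).** By (6), $v_t=S(t)v_0-\mathcal JF(t)$. Write $S(t)v_0=S(t-s/2)S(s/2)v_0$ and use smoothing. This shows that $S(t)v_0$ satisfies (i) and (ii) with a constant independent of $Q$. It also shows that its time increments are $\lesssim Rs^{-\mu}\lambda/s$.

By (22) and Lemma 6, increments of $\mathcal JF$ are
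$$\lesssim Q^3R^3\lambda^\alpha=Q^3\eta^2\,Rs^{-\mu}(\lambda/s)^\alpha.$$
Since $\mathcal JF(0)=0$, both (i) and (ii) hold with the constant in (19).

**Step 4: (iii).** Fix $s<t$ as in (iii), and fix $x$. Put $\tilde F=F-H-3v_s(x)X$, where $v_s(x)$ is frozen. Then
$$E_{st}(x)=\big(S(t)v_0-S(s)v_0\big)(x)-\big(\mathcal J\tilde F(t,x)-\mathcal J\tilde F(s,x)\big).$$
With $d$ as in Lemma 6 and $\lambda'=t'-s'$, we claim that
$$|\tilde F_{s't'}(x')|_{\lambda'}\lesssim Q^3R^3\lambda'^a(d/s)^{2\omega}\qquad(s'<t'\le t).\tag{23}$$

Suppose first that $d\ge s/8$. Then (22) and (9) handle $F$ and $H$. For the remaining term,
$$|v_s(x)X_{s't'}|_{\lambda'}\le QR^3\lambda'^a(\lambda'/s)^\mu\max(1,\lambda'/s)^\theta.$$
This suffices, because $\lambda'\le d$ and $\mu+\theta\le2\omega$.

Now suppose that $d<s/8$. Then $s'$, $t'$ and their neighbouring grid points lie in $[3s/4,5s/4]$. For $s',t'\in\mathbb D$, combine (21) with
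$$\big|(v_{s'}(x')-v_s(x))X_{s't'}(x')\big|_{\lambda'}\lesssim QR^3s^{-\mu}(d/s)^\alpha\lambda'^{a+\mu}\le QR^3\lambda'^a(d/s)^{2\omega}.$$
On parts of a cell, use the constancy of $\tilde F^\flat$, the diagonal case for $\tilde F^\sharp$, and (P3). This proves (23).

By Lemma 6, the increment of $\mathcal J\tilde F$ is
$$\lesssim Q^3R^3\lambda^\alpha(\lambda/s)^{2\omega}=Q^3\eta^2\,Rs^{-\mu}(\lambda/s)^{\alpha+2\omega}.$$
This proves (19). Estimate (17) follows from (i) and Step 3.

To prove (18), repeat Steps 1 and 2 with $v^3$ removed from $F$ and from $\Gamma$. Every remaining term contains a noise factor. We replaced its constant $\mathfrak Z$ by $R^{\deg}$, whereas in fact $\mathfrak Z\le(\mathfrak Z/R)R^{\deg}$. Keeping the factor $\mathfrak Z/R$ gives (18). ∎

## 6. Proof of the main results

Let $C_S=\sup_t\|S(t)\|_{L^\infty\to L^\infty}$.

### 6.1 The global bound

**Proposition 9.** For every solution of (2), every $\epsilon>0$ and $0<t\le T$,
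$$\|v_t\|_\infty\le C_\epsilon\big(t^{-1/2-\epsilon}+\mathfrak Z^{10}+\bar u_0^{\,2}\big).$$

*Proof.* Let $M(t)=\sup_{[t,T]}\|v\|_\infty$, which is finite. Fix $\delta\in(0,\frac1{10}]$, and put $M_*=C_*(\mathfrak Z^{10}+\bar u_0^{\,2})$ with $C_*$ large depending on $\delta$. We claim that
$$M:=M(t_0)\ge M_*\quad\Longrightarrow\quad\|v_t\|_\infty\le M/2\ \text{ for }t_0+M^{-2+2\delta}\le t\le T.\tag{24}$$

Choose $\ell$ by $C_SM\ell^{1/4}=\eta_0$, and put $R=\eta_0\ell^{-\omega}$. Then $R\ell^{-\mu}=C_SM$ and $R\asymp M^{1/2-4\kappa}$. Since $\mathfrak Z\le M^{1/10}$, we have $\mathfrak Z/R\le M^{-1/3}$ for large $C_*$.

Proposition 8 therefore applies to the diagonal pair, from every starting time in $[t_0,T]$. Extend $f=F-v^3$ by zero outside $[t_0,T]$. By (18),
$$\|f_{st}\|_\infty\lesssim M^{-1/3}\ell^{1/4}\big((t-s)/\ell\big)^a\qquad(t-s\le\ell).$$

On each interval $[t_0+k\ell,t_0+(k+1)\ell)$, let $g_0$ be the time average of $f$. Then
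$$|g_0|\lesssim M^{-1/3}\ell^{-3/4}\lesssim M^{8/3}.$$
The function $f-g_0$ integrates to zero over each of these intervals. So for all $s<t$,
$$\|(f-g_0)_{st}\|_\infty\lesssim M^{-1/3}\ell^{1/4}\min\big(1,(t-s)/\ell\big)^a.$$
By (8), the function $w=\mathcal J(f-g_0)$ satisfies $|w|\lesssim M^{-1/3}\ell^{-1/4}\lesssim M^{2/3}$.

The function $y=v+w$ has mean $\bar u_0$. On $[t_0,T]$ it solves
$$\partial_ty=\Delta(-\Delta y+y^3+g),\qquad g=g_0+v^3-y^3,\qquad|g|\lesssim M^{8/3}.$$
For large $C_*$, Theorem 3 applies with $G=M^{1-\delta}$. For $t\ge t_0+G^{-2}$ it gives
$$\|v_t\|_\infty\le C_\delta M^{1-\delta^2}+CM^{2/3}\le M/2.$$
This proves (24).

Now suppose that $M(t)>M_*$. Set $t_0=0$ and $t_{j+1}=t_j+M(t_j)^{-2+2\delta}$. Let $i$ be the last index with $t_i\le t$. By (24), $M(t_j)\ge2^{i-j}M(t)$ for $j\le i$. Hence
$$t<t_{i+1}\le CM(t)^{-2+2\delta}.$$
Thus $M(t)\le\max(M_*,Ct^{-1/(2-2\delta)})$, and $\delta$ may be taken arbitrarily small. ∎

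### 6.2 Proof of Theorem 1

Write $\|\cdot\|$ for the norm of $\mathcal C^{-1/2-4\kappa}=\mathcal C^{-4\mu}$. Take a pair whose initial data before projection are $u_0^\sharp=u_0$ and $u_0^\flat$. Put $\varepsilon_0=N^{-4\theta}+\|u_0^\flat-u_0\|$.

We show that there is $\Xi_0=\exp(C\mathfrak R^{41})$ such that, if $\Xi_0\varepsilon_0\le1$, then
$$\|v^\sharp_t\|_\infty\le C\mathfrak R^{10}t^{-\mu},\qquad\|\mathsf Dv_t\|_\infty\le\Xi_0\,\varepsilon_0\,t^{-1/4}\qquad(t\in\mathbb D\cap(0,T]).\tag{25}$$

**The initial layer.** For $t\le1$ we have the standard bounds
$$\|S(t)\phi\|_\infty\lesssim t^{-\mu}\|\phi\|,\qquad\|\Pi_N\phi\|_\infty\lesssim N^{4\mu}\|\phi\|,\qquad\|S(t)(\Pi^\flat-\Pi^\sharp)\phi\|_\infty\lesssim N^{-4\theta}t^{-\mu-\theta}\|\phi\| .$$
So Proposition 8 applies at $t_0=0$ with $\varepsilon=\varepsilon_0$, with $R=C\mathfrak R$, and with a power of two $\ell_0\asymp\mathfrak R^{-1/\omega}$. Since $\mu+\theta<\frac14$, it gives
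$$\|v_t^\sharp\|_\infty\lesssim\mathfrak Rt^{-\mu},\qquad\|\mathsf Dv_t\|_\infty\lesssim\mathfrak R\,\varepsilon_0t^{-1/4}\qquad(t\le\ell_0).$$

**Later times.** Since $1/\omega<10$, Proposition 9 gives $\|v_t^\sharp\|_\infty\le M:=C\mathfrak R^{10}$ on $[\ell_0/2,T]$. Choose a sufficiently small power of two $\ell\asymp M^{-4}$, with
$$\ell\le\ell_0/2,\qquad C_S(M+2)\ell^{1/4}\le\eta_0,\qquad R:=\eta_0\ell^{-\omega}\ge\mathfrak Z.$$

Suppose that $t_0\in\mathbb D\cap[\ell_0/2,T]$ and $\|\mathsf Dv_{t_0}\|_\infty\le\varepsilon$, where $N^{-4\theta}\le\varepsilon\le1$. Then for $t\le\ell$,
$$|S(t)v_{t_0}|_t\le C_S(M+2)\le Rt^{-\mu}.$$
Proposition 8 yields
$$\|\mathsf Dv_{t_0+\ell}\|_\infty\le C\varepsilon\ell^{-1/4-\theta}\le\varepsilon/\ell .$$

Every $t\in\mathbb D\cap[\ell_0,T]$ is reached from $[\ell_0/2,\ell_0]$ in at most $T/\ell$ such steps. The total factor is at most
$$C\mathfrak R\,\ell_0^{-1/4}\ell^{-T/\ell}\le\exp(C\mathfrak R^{41}).$$
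The condition $\Xi_0\varepsilon_0\le1$ ensures that $\varepsilon\le1$ at every step and that $\tau\le\ell$. In particular $\ell,\ell_0\in\mathbb D$. This proves (25).

**Conclusion.** We apply (25) to four kinds of pair.

- Take (2) at levels $N$ and $2N$. The errors are summable over dyadic $N$. This gives the limit $v$, with error at most $C\Xi_0N^{-4\theta}t^{-1/4}$.
- Take (2) with two different cutoffs. This shows that the limits agree.
- Take (2) with two different initial data, and let $N\to\infty$. This gives local Lipschitz dependence.
- Take (3) and (2) at level $N$. Since $4\theta=\frac12-32\kappa$, this gives (c), after enlarging the constant in $\Xi$.

The second bound in (17) passes to the limit. It shows that $v(t)-S(t)(u_0-Z_0)\to0$ uniformly as $t\downarrow0$, so $u(t)\to u_0$ in distributions. This completes (a). Part (b) follows by letting $N\to\infty$ in Proposition 9. ∎

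### 6.3 Proof of Corollary 2

We have $\|(1-\Pi_N)Z_T\|_{H^{-1}}\lesssim\mathfrak ZN^{-1/2+4\kappa}$. Since $\kappa$ is arbitrary, Theorem 1(c) gives statement 1.

For statement 2, the $H^{-1}$ error is at least a constant times
$$\Big(\sum_{N<|k|\le2N}|k|^{-2}|\hat Z_T(k)|^2\Big)^{1/2}-N^{-1}\|v(T)\|_{L^2}.$$
The sum has mean $\asymp N^{-1}$ and variance $O(N^{-5})$. Chebyshev's inequality and the Borel–Cantelli lemma give the claim.

For statement 3, consider the event $\{\Xi\le N^\kappa\}$. On it, $\|u(T)\|_{H^{-1}}\le C\mathfrak R^{10}\le C(\log N)^{10/41}$. So for large $N$ no truncation occurs, and the error is at most $CN^{-1/2+33\kappa}$.

By the tail bound on $\mathfrak Z$, the complement has probability at most $C\exp(-(\log N)^{c'})$ for some $c'\in(0,1)$. On the complement, the error is at most $\log N+C\mathfrak R^{10}$. The Cauchy–Schwarz inequality gives statement 3 for any $c<c'$. ∎
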